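\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\pv}{\mathrm{p.v.}\!}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Half-wave maps in three and higher dimensions]{Global regularity and scattering for half-wave maps in three and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35L05, 35B40}
\keywords{half-wave maps, critical Sobolev space, endpoint bilinear estimate}

\begin{abstract}
We prove global regularity and scattering for half-wave maps into $S^2$ in all spatial dimensions $n\geq 3$, for data which are small in the critical Sobolev space $\dot H^{\frac n2}$. More generally, the $\dot H^{\frac n2}$ norm may be large if the $\dot B_2^{\frac n2,\infty}$ norm is correspondingly small. In dimension two we exhibit arbitrarily small data which do not scatter.
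\end{abstract}

\maketitle

\section{The problem}

Fix $n\geq 2$ and the point $p=(0,0,1)$ of the unit sphere $S^2\subset\R^3$, and write $|D|=(-\triangle)^{\frac12}$. A {\it half-wave map} is a solution $u=(u^1,u^2,u^3):I\times\R^n\to S^2$ of
\begin{equation}\label{eq:hwm}
\partial_t u=u\times|D|u,\qquad u(0,\cdot)=u_0 .
\end{equation}
We call $u_0$ {\it smooth} if $u_0-p\in H^m$ for all $m$, and we call $u$ smooth if $u-p\in C^1(I;H^m)$ for all $m$. Up to a rotation, this covers all $C^\infty$ data which are constant outside a compact set. Smooth solutions conserve the energy
\[
\mathcal E(u)=\big\||D|^{\frac12}u\big\|_{L^2}^2 .
\]
The scaling $u\mapsto u(\lambda t,\lambda x)$ preserves the norms of the spaces $\dot B_2^{\frac n2,1}\subset\dot H^{\frac n2}\subset\dot B_2^{\frac n2,\infty}$. These are the $\ell^1$, $\ell^2$ and $\ell^\infty$ norms of the sequence $2^{\frac{kn}2}\|P_ku\|_{L^2}$, where the $P_k$ are Littlewood-Paley multipliers.

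The equation arises as a continuum limit of Haldane-Shastry spin chains, see \cite{ZS}, \cite{LS}. For $n=1$ it is energy critical and completely integrable, and we refer to \cite{GL}, \cite{TT} for recent work on that case. For $n\geq2$ it is energy supercritical.

Krieger and Sire \cite{KS} rewrote \eqref{eq:hwm} as a wave equation and proved global regularity for $n\geq5$ and data small in $\dot B_2^{\frac n2,1}$. Kiesenhofer and Krieger \cite{KK} reached $n=4$. The Besov norm was replaced by the $\dot H^{\frac n2}$ norm by Liu \cite{Liu} for $n\geq5$, and by Reyes Farina and Schikorra \cite{RS} for $n\geq4$. All these proofs use Strichartz norms of type $L^2_tL^q_x$. For $n=3$ even the $L^2_tL^\infty_x$ estimate is false \cite{KM1}, \cite{T3}, and the nonlocal terms lack the null structure which makes up for this in the case of wave maps \cite{T2}. The best previous result in three dimensions that we know of is due to Marsden \cite{Mar}. It requires smallness of
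\[
\big\|\la\Omega\ra u_0\big\|_{\dot B_2^{\frac32,1}}+\max_{i,j}\big\|\la\Omega\ra (x_i\partial_ju_0)\big\|_{\dot B_2^{\frac32,1}},
\]
where $\la\Omega\ra$ stands for up to one angular derivative.

We settle the three-dimensional problem in the critical Sobolev space, with no weights and no angular regularity. We also weaken the smallness condition in every dimension $n\geq 3$.

\begin{thm}\label{thm:Main}
Let $n\geq3$ and $R>0$. There are $\epsilon>0$ and $C_R$, depending only on $n$ and $R$, with the following property. If $u_0:\R^n\to S^2$ is smooth and
\begin{equation}\label{eq:data}
\|u_0\|_{\dot H^{\frac n2}}<R,\qquad \|u_0\|_{\dot B_2^{\frac n2,\infty}}<\epsilon,
\end{equation}
then \eqref{eq:hwm} has a unique global smooth solution, and $\|u(t)-p\|_{L^\infty}\to0$ as $|t|\to\infty$. Moreover, there are $f_\pm\in L^2(\R^n;\C)$ such that for $\frac12\leq\sigma\leq n$
\begin{gather}
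\sup_{t\in\R}\|u(t)\|_{\dot H^\sigma}\leq C_R\|u_0\|_{\dot H^\sigma},\label{eq:bounds}\\
\lim_{t\to\pm\infty}\Big(\big\|(u^1+iu^2)(t)-e^{it|D|}f_\pm\big\|_{\dot H^\sigma}+\big\|u^3(t)-1\big\|_{\dot H^\sigma}\Big)=0.\label{eq:scatter}
\end{gather}
In particular, all this holds whenever $\|u_0\|_{\dot H^{\frac n2}}$ is sufficiently small.
\end{thm}

The flow extends to data of critical regularity.

\begin{thm}\label{thm:rough}
With $n,R,\epsilon$ as above, let $\mathcal D$ be the set of $S^2$-valued maps in $p+H^{\frac n2}$ which satisfy \eqref{eq:data}. Smooth maps are dense in $\mathcal D$. The map $u_0\mapsto u$ has a unique continuous extension from $\mathcal D$ to $C(\R;p+H^{\frac n2})$, equipped with locally uniform convergence. The resulting maps solve \eqref{eq:hwm} and satisfy \eqref{eq:bounds}, \eqref{eq:scatter} for $\frac12\leq\sigma\leq\frac n2$.
\end{thm}

Finally, the decay in Theorem~\ref{thm:Main} fails in the plane.

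\begin{thm}\label{thm:2d}
Let $n=2$, $m\geq2$ and $\epsilon>0$. There is $u_0:\R^2\to S^2$ with $u_0-p\in C_0^\infty$ and $\|u_0-p\|_{H^m}<\epsilon$ whose maximal smooth solution satisfies $\inf_t\|u(t)-p\|_{L^\infty}>0$.
\end{thm}

The main new ingredient is Lemma~\ref{lem:key}. In high dimensions the $L^2_tL^\infty_x$ bound serves to multiply $L^\infty_tL^2_x$ into $L^2_{t,x}$. We show that in three dimensions a free wave of unit frequency still has this multiplier property, without loss, on all waves of bounded quadratic variation. The resulting norms depend only on the modulus of a function. It is therefore enough to write \eqref{eq:hwm} as a scalar equation with cubic nonlinearity, and no null forms are needed. To allow large $R$, we show that the large part of this nonlinearity is skew-adjoint, and we use an Osgood type argument in the frequency variable.

\begin{rem}
Condition \eqref{eq:data} admits data with $\dot H^{\frac n2}$ norm close to $R$, for instance many small bumps with disjoint supports at widely separated scales. In Theorem~\ref{thm:rough}, uniqueness is asserted among limits of smooth solutions; see \cite{ERS} for other uniqueness results. Theorem~\ref{thm:2d} excludes scattering in $\dot H^{\frac12}\cap\dot H^2$, which would imply uniform decay. It does not decide whether small data in the plane give global smooth solutions, and we leave that question open.
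\end{rem}

\section{Passage to a scalar half-wave equation}\label{sec:passage}

Let $\chi(\xi)$ be smooth, real and radial, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. Put
\begin{gather*}
P_k=\chi(2^{-k}D)-\chi(2^{1-k}D),\qquad Q_k=P_{k-1}+P_k+P_{k+1},\\
Q=Q_0,\qquad \tilde Q=\sum_{|k|\leq2}P_k,\qquad \Lambda=|D|\tilde Q .
\end{gather*}
The kernels $\kappa$ of $P_0$ and $\lambda$ of $\Lambda$ are real, even Schwartz functions. We write $d_hf=f(\cdot+h)-f$ and $\la y\ra=\max\{1,|y|\}$, and we extend the dot product bilinearly to $\C^3$. Implied constants depend only on $n$ unless otherwise indicated.

We have $|D|f=-\pv\int d_hf\,K(h)\,dh$, where $K(h)$ is a positive multiple of $|h|^{-n-1}$. Hence \eqref{eq:hwm} reads
\begin{equation}\label{eq:kernelform}
\partial_tu(x)=-\pv\int u(x)\times u(x+h)\,K(h)\,dh .
\end{equation}
If $H(y,y')=-H(y',y)$, then exchanging $y$ and $y+h$ gives
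\begin{equation}\label{eq:sym}
\int f(y)\,\pv\int H(y,y+h)K(h)\,dh\,dy=-\frac12\iint d_hf(y)H(y,y+h)K(h)\,dh\,dy .
\end{equation}
The same holds with $h$ restricted to $|h|\leq1$. In all our applications the right side converges absolutely.

\medskip
{\it The frame.} We attach a frame to each mollification of $u$. This is a version of Tao's microlocal gauge \cite{T1}, with a continuous scale parameter as in \cite{ST}. Let $u$ be a smooth solution on $I=[0,T]$ with $\sup_{k,t}2^{\frac{kn}2}\|P_ku(t)\|_{L^2}\leq\delta\ll1$. For $s>0$ put $U(s)=p+\chi(sD)(u-p)$. Then
\[
|\nabla_{s,x}U(s)|\lesssim\delta s^{-1},\qquad \|u-U(s)\|_{L^2_x}\lesssim\delta s^{\frac n2}.
\]
Averaging over a ball of radius $s$, as in \cite{SU}, gives $\big||U|-1\big|\lesssim\delta$. So $\nu=U/|U|$ is well defined, and $|\partial\nu|\lesssim|\partial U|$ for every first order derivative. Solve
\[
\partial_sO=\big(\partial_s\nu\,\nu^T-\nu\,\partial_s\nu^T\big)O,\qquad O|_{s=\infty}=\mathrm{Id}.
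\]
Since $u-p\in C^1(I;L^2)$, the coefficient matrix and its first derivatives in $(t,x)$ are bounded by $C_us^{-1-\frac n2}$ for large $s$. Thus $O$ exists, is $C^1$, takes values in $SO(3)$, and $\nabla_{t,x}O\to0$ as $s\to\infty$. Also $Op=\nu$, as both sides solve the same ODE. Set $e=e_1+ie_2=O(1,i,0)^T$. Then $(e_1,e_2,\nu)$ is a positive orthonormal frame and, with $\partial_0=\partial_t$,
\begin{equation}\label{eq:frame}
\partial_se=-(e\cdot\partial_s\nu)\nu,\qquad \partial_\alpha e=-iA_\alpha e-(e\cdot\partial_\alpha\nu)\nu,\qquad A_\alpha:=e_2\cdot\partial_\alpha e_1
\end{equation}
for $0\leq\alpha\leq n$. Since $e_2\cdot\partial_se_1=0$, we have
\[
\partial_sA_\alpha=(e_2\cdot\partial_s\nu)(e_1\cdot\partial_\alpha\nu)-(e_2\cdot\partial_\alpha\nu)(e_1\cdot\partial_s\nu),
\]
and therefore
\begin{equation}\label{eq:A}
|A_\alpha(s)|\leq\int_s^\infty|\partial_s\nu(s')|\,|\partial_\alpha\nu(s')|\,ds',\qquad |\nabla_xe(s)|\lesssim\delta s^{-1}.
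\end{equation}
Our scalar unknowns are
\[
\phi_k=Q_k\big(e(2^{-k})\cdot P_ku\big),\qquad k\in\Z .
\]

\medskip
{\it The equation.} By scaling it is enough to consider $k=0$. When no scale is indicated, $e,\nu,A_\alpha$ are taken at $s=1$. Put
\[
z=P_0u,\qquad \zeta=e\cdot z,\qquad \eta=\nu\cdot z,
\]
so that $|z|^2=|\zeta|^2+\eta^2$ and $\phi_0=Q\zeta$. For fixed $(t,x)$ consider the following functions of $y\in\R^n$:
\[
w(y)=u(x+y)-\nu(x),\qquad w_\hi(y)=\sum_{j\geq-3}P_ju(x+y),\qquad w_\lo=w-w_\hi .
\]
The spectrum of $w_\lo$ lies in $\{|\xi|\leq\frac18\}$. As $|u|=|\nu|=1$,
\[
e(x)\cdot u(x+y)=e(x)\cdot w(y),\qquad \nu(x)\cdot u(x+y)=1-\tfrac12|w(y)|^2 .
\]
Since $\int\kappa=0$, it follows that
\begin{equation}\label{eq:eta}
\eta=-\frac12\int\kappa(y)|w(y)|^2\,dy .
\end{equation}
This is our form of the cancellation $P_0(u\cdot u)=0$ used in \cite{T1}, \cite{KS}. Next, for $a,b\in\R^3$ one has $e\cdot(a\times b)=i(\nu\cdot a)(e\cdot b)-i(\nu\cdot b)(e\cdot a)$. Apply this to $\partial_tu(x+y)$ with the frame frozen at $x$, and integrate against $\kappa(y)$. The result is $e\cdot\partial_tz=ie\cdot\Lambda z+i\cT(w,w,w)$, where
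\[
\cT(a_1,a_2,a_3)=\frac12\int\kappa(y)\Big[(e(x)\cdot a_1)\,|D_y|(a_2\cdot a_3)-(a_2\cdot a_3)\,|D_y|(e(x)\cdot a_1)\Big]dy .
\]
Commuting $e$ with $\partial_t-i\Lambda$, we obtain
\begin{equation}\label{eq:zeta}
\begin{split}
(\partial_t-i\Lambda)\zeta={}&\partial_te\cdot z+i\cT(w,w,w)\\
&-i\int\!\!\int_0^1\lambda(h)\sum_{j=1}^nh_j\,\partial_je(x+\theta h)\cdot z(x+h)\,d\theta\,dh .
\end{split}
\end{equation}
The main part of the right side will be $\cL\zeta$, where
\begin{gather*}
\cL f=-i(A_0+W)f-\int\!\!\int_0^1\lambda(h)\sum_{j=1}^nh_jA_j(x+\theta h)f(x+h)\,d\theta\,dh,\\
W=\frac12\int_{|h|>1}|w_\lo(h)|^2K(h)\,dh .
\end{gather*}
The functions $A_\alpha$ and $W$ are real, bounded and continuous, and the integral operator in $\cL$ has a real antisymmetric kernel. Hence $\cL(t)$ is a strongly continuous family of bounded skew-adjoint operators on $L^2$.

\section{Technical preliminaries}

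Write $S(t)=e^{it|D|}$. A {\it step wave} with $L$ steps is a function
\[
\psi=\sum_{j=1}^L1_{I_j}(t)S(t)g_j,
\]
where the $I_j$ are disjoint intervals and $g_j\in L^2(\R^n)$. Its {\it amplitude} is $\max_j\|g_j\|_{L^2}$. We call $\psi$ {\it normalized} if its amplitude is at most $(\log_2(2L))^{-\frac12}$. For measurable functions on $\R^{1+n}$ define
\begin{gather*}
\|f\|_M=\sup_{\psi\ \text{normalized}}\|f\psi\|_{L^2_{t,x}},\\
\|g\|_E=\sup_{\|f\|_M\leq1}\|fg\|_{L^2_{t,x}},\qquad \|F\|_N=\sup_{\|g\|_E\leq1}\|Fg\|_{L^1_{t,x}} .
\end{gather*}
Functions given on a time interval are extended by zero. The three norms replace $L^2_tL^\infty_x$, $L^\infty_tL^2_x$ and $L^1_tL^2_x$, and they scale in the same way. They depend only on the modulus of the function, and monotonically so. They are invariant under spatial translations, and they obey Minkowski's integral inequality and monotone convergence. In particular, convolution with an $L^1_x$ kernel is bounded in each of them. The definitions give
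\begin{equation}\label{eq:holder}
\begin{gathered}
\|fg\|_{L^2_{t,x}}\leq\|f\|_M\|g\|_E,\qquad \|fG\|_N\leq\|f\|_M\|G\|_{L^2_{t,x}},\\
\|f\|_M\leq\|f\|_{L^2_tL^\infty_x},\qquad \|g\|_{L^\infty_tL^2_x}\leq\|g\|_E .
\end{gathered}
\end{equation}
Thus a product of two factors in $M$ and one in $E$ lies in $N$.

\begin{lem}\label{lem:key}
For $n\geq3$ we have $\|S(t)\tilde Qf\|_M\lesssim\|f\|_{L^2}$.
\end{lem}

\begin{proof}
Let $\psi$ be a step wave with $L$ steps and amplitude at most $1$. For $G\in L^2_{t,x}$ with compact support in time, put $\mathcal JG=\int S(-t)\tilde Q(\bar\psi G)(t)\,dt$. By duality we must show
\begin{equation}\label{eq:dual}
\|\mathcal JG\|_{L^2}^2\lesssim\log(2L)\|G\|_{L^2_{t,x}}^2 .
\end{equation}
By stationary phase, the kernel of $S(t)\tilde Q^2$ is bounded by $C(1+|t|)^{-\frac{n-1}2}$. Also $\|(\bar\psi G)(t)\|_{L^1}\leq\|G(t)\|_{L^2}$. Hence
\begin{equation}\label{eq:TT}
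|\la\mathcal JG_1,\mathcal JG_2\ra|\lesssim\iint\frac{\|G_1(t)\|_{L^2}\|G_2(t')\|_{L^2}}{(1+|t-t'|)^{\frac{n-1}2}}\,dt\,dt' .
\end{equation}
For $n\geq4$ this proves \eqref{eq:dual}. Let $n=3$.

If $L=1$, then \eqref{eq:dual} follows from the bilinear estimate of Klainerman and Machedon \cite{KM1}, \cite{KM2},
\[
\|S(t)\tilde Qf\cdot S(t)g\|_{L^2_{t,x}}\lesssim\|f\|_{L^2}\|g\|_{L^2}.
\]
We recall its proof. By Plancherel and Cauchy-Schwarz it suffices to bound, for $\tau>|\xi|>0$, the integral of the Dirac measure
\[
\int_{|\xi'|\leq8}\delta_0(\tau-|\xi'|-|\xi-\xi'|)\,d\xi'=\frac{2\pi}{|\xi|}\int_{0\leq r\leq8,\ |2r-\tau|\leq|\xi|}r(\tau-r)\,dr .
\]
The range of $r$ has length at most $\min\{8,|\xi|\}$, and $\tau-r\leq8+|\xi|$ on it. So the integral is $O(1)$.

For general $L$ we bisect, as in the Rademacher-Menshov theorem. Order the $I_j$ from left to right. Let $C_m$ be the best constant in $\|\mathcal JG\|^2\leq C_m\|G\|^2$ for $G$ supported on at most $2^m$ consecutive intervals. We have just seen that $C_0\lesssim1$. For $m\geq1$ write $G=G_1+G_2$, where each part lives on at most $2^{m-1}$ consecutive intervals and $G_1$ lies to the left of $G_2$. Hilbert's inequality says that the kernel $(t+t')^{-1}$ is bounded on $L^2(0,\infty)$. So \eqref{eq:TT} gives $|\la\mathcal JG_1,\mathcal JG_2\ra|\lesssim\|G_1\|\|G_2\|$. As $\|G\|^2=\|G_1\|^2+\|G_2\|^2$, we get $C_m\leq C_{m-1}+O(1)$. This proves \eqref{eq:dual}.
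\end{proof}

For a compact interval $J$ and right-continuous $\psi:J\to L^2$, let
\[
\|\psi\|_{V(J)}=\sup_{t\in J}\|\psi(t)\|_{L^2}+\sup_{t_0<t_1<\dots}\Big(\sum_j\big\|S(-t_j)\psi(t_j)-S(-t_{j-1})\psi(t_{j-1})\big\|_{L^2}^2\Big)^{\frac12}.
\]
This is the $V^2$ norm of \cite{KT}, \cite{HHK}, which was applied to wave maps in \cite{CH}. The stopping time decomposition and the duality argument in the next two proofs come from that theory.

\begin{lem}\label{lem:V}
Let $J_1,\dots,J_L$ be compact intervals with disjoint interiors, and suppose $\|\psi_j\|_{V(J_j)}\leq1$. Then $\big\|\sum_j1_{J_j}\psi_j\big\|_E\lesssim\sqrt{\log(2L)}$.
\end{lem}

\begin{proof}
Fix $m\geq0$. On $J_j$ let $t_0=\min J_j$, and let $t_{i+1}$ be the infimum of the $t>t_i$ with $\|S(-t)\psi_j(t)-S(-t_i)\psi_j(t_i)\|_{L^2}>2^{-m}$. By right-continuity the increment from $t_i$ to $t_{i+1}$ is at least $2^{-m}$, so the process ends after at most $4^m$ steps. Replace $\psi_j$ by $S(t-t_i)\psi_j(t_i)$ from $t_i$ up to the next stopping time. This gives a step wave $\psi^{(m)}$ with $O(4^mL)$ steps, within $2^{-m}$ of $\sum_j1_{J_j}\psi_j$ in $L^\infty_tL^2_x$. With $\psi^{(-1)}=0$, the difference $\psi^{(m)}-\psi^{(m-1)}$ has $O(4^mL)$ steps and amplitude $O(2^{-m})$. Normalized step waves have $E$ norm at most $1$. So this difference has $E$ norm $\lesssim2^{-m}(m+\log(2L))^{\frac12}$, and we sum over $m$.
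\end{proof}

Put $\Theta(r)=(2+r)\log(2+r)$. The growth rate of the first constant in the next estimate matters, because we shall use $\int^\infty dr/\Theta(r)=\infty$.

\begin{prop}\label{prop:linear}
Let $n\geq3$ and $I=[0,T]$. Let $\mathcal A(t)$, $t\in I$, be a strongly continuous family of bounded skew-adjoint operators on $L^2$ with $\|\mathcal Af\|_N\leq\Gamma\|f\|_E$. If $\phi=\tilde Q\phi\in C^1(I;L^2)$ solves $(\partial_t-i|D|)\phi=\mathcal A\phi+F$, then
\[
\|\phi\|_{V(I)}+\|\phi\|_M\lesssim\Theta(\Gamma)^{\frac12}\|\phi(0)\|_{L^2}+\Theta(\Gamma)^{\frac32}\|F\|_N .
\]
\end{prop}

\begin{proof}
Put $F'=\mathcal A\phi+F$. We first claim that for $J=[a,b]\subset I$
\begin{equation}\label{eq:duhamel}
\|\phi\|_{V(J)}+\|1_J\phi\|_M\lesssim\|\phi(a)\|_{L^2}+\sup_{\|\psi\|_{V(J)}\leq1}\int_J|\la F',\psi\ra|\,dt .
\end{equation}
The increments of $S(-t)\phi(t)$ are $\int_{t_{j-1}}^{t_j}S(-t)F'\,dt$. Pairing them with $g_j$, where $\sum\|g_j\|_{L^2}^2\leq1$, amounts to testing $F'$ against $\sum1_{[t_{j-1},t_j)}S(t)g_j$. This function has $V(J)$ norm at most $3$, which proves the bound for $\|\phi\|_{V(J)}$. Next, let $\psi$ be normalized and $\|G\|_{L^2(J\times\R^n)}\leq1$. Duhamel's formula gives
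\begin{gather*}
\int_J\la\phi\psi,G\ra\,dt=\la\phi(a),\vartheta(a)\ra+\int_J\la F',\vartheta\ra\,dt,\\
\vartheta(t):=\int_t^bS(t-t')\tilde Q(\bar\psi G)(t')\,dt' .
\end{gather*}
By \eqref{eq:dual}, the increment of $S(-t)\vartheta(t)$ over any $J'\subset J$ has norm $\lesssim\|G\|_{L^2(J'\times\R^n)}$. Thus $\|\vartheta\|_{V(J)}\lesssim1$, and \eqref{eq:duhamel} follows.

Now let $\varrho(J)$ be the supremum of $\int_J|\la\mathcal A\psi,\psi'\ra|\,dt$ over $\psi,\psi'$ in the unit ball of $V(J)$. Restricting the test functions, or extending them as free waves, shows that for $b\leq b'$
\[
\varrho([a,b])\leq\varrho([a,b'])\leq\varrho([a,b])+(b'-b)\sup_t\|\mathcal A(t)\| .
\]
Given a small $c=c(n)>0$, we can therefore divide $I$ into consecutive intervals $J_1,\dots,J_L$ with $\varrho(J_j)=c$ for $j<L$ and $\varrho(J_L)\leq c$. Glue test functions on these intervals together and apply Lemma~\ref{lem:V}. This gives $(L-1)c\lesssim\Gamma\log(2L)$, and hence $L\lesssim\Theta(\Gamma)$.

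Let $Y=\sup_I\|\phi(t)\|_{L^2}$. On each $J_j$ the contribution of $\mathcal A\phi$ to \eqref{eq:duhamel} can be absorbed on the left. Using Lemma~\ref{lem:V} for the contribution of $F$, we get
\begin{equation}\label{eq:pieces}
\|\phi\|_{V(J_j)}+\|1_{J_j}\phi\|_M\lesssim Y+\|F\|_N .
\end{equation}
Since $\mathcal A$ is skew-adjoint,
\[
Y^2\leq\|\phi(0)\|_{L^2}^2+2\|F\|_N\|\phi\|_E\leq\|\phi(0)\|_{L^2}^2+CL\|F\|_N(Y+\|F\|_N).
\]
So $Y\lesssim\|\phi(0)\|_{L^2}+L\|F\|_N$. Finally,
\[
\|\phi\|_M^2\leq\sum_j\|1_{J_j}\phi\|_M^2,\qquad \|\phi\|_{V(I)}^2\lesssim\sum_j\|\phi\|_{V(J_j)}^2 .
\]
For the second inequality, note that at most two increments of a given partition enter or leave any one $J_j$. Inserting \eqref{eq:pieces} finishes the proof.
\end{proof}

The last two lemmas hold for all $n\geq2$.

\begin{lem}\label{lem:diff}
If $u,\tilde u$ are smooth solutions and $X=u-\tilde u$, then
\[
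\Big|\frac d{dt}\|X\|_{L^2}^2\Big|\leq\frac12\iint|X(x)|\,|X(x+h)|\,|d_hu(x)|\,|d_h\tilde u(x)|\,K(h)\,dh\,dx .
\]
In particular, smooth solutions are unique and conserve $\|u-p\|_{L^2}$.
\end{lem}

\begin{proof}
Let $a,b$ be the values of $u$ at $x,x+h$, and let $\tilde a,\tilde b$ be those of $\tilde u$. By \eqref{eq:kernelform} and \eqref{eq:sym}, the derivative equals $-\iint\Delta\,K(h)\,dh\,dx$, where
\[
\Delta=(a-\tilde a-b+\tilde b)\cdot(a\times b-\tilde a\times\tilde b)=\det(b-a,\tilde a-a,\tilde b-a).
\]
We need a classical bound for the volume of an inscribed tetrahedron, and may assume the four points are distinct. The inversion $q^*=(q-a)/|q-a|^2$ maps $S^2\setminus\{a\}$ to a plane at distance $\frac12$ from the origin. Hence
\[
|\det(b^*,\tilde a^*,\tilde b^*)|\leq\tfrac12|b^*-\tilde b^*|\,|\tilde a^*-\tilde b^*| .
\]
Since $|q^*-r^*|=|q-r|/(|q-a||r-a|)$, this says that
\[
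|\Delta|\leq\tfrac12|a-\tilde a|\,|b-\tilde b|\,|a-b|\,|\tilde a-\tilde b| .
\]
Uniqueness follows by Gronwall's inequality. The conservation law is the case $\tilde u=p$.
\end{proof}

\begin{lem}\label{lem:local}
Smooth data have a smooth solution on a maximal interval $(T_-,T_+)$. If $T_+<\infty$, then $\|\nabla u(t)\|_{L^\infty}+\||D|u(t)\|_{L^\infty}$ is unbounded on $[0,T_+)$.
\end{lem}

\begin{proof}
For $f=\partial_x^\alpha(u-p)$ with $|\alpha|\leq m$, we have
\[
\int f\cdot(u\times|D|f)\,dx=\frac12\int f\cdot\big(u\times|D|f-|D|(u\times f)\big)\,dx .
\]
Calder\'on's estimate $\|[|D|,a]\|_{L^2\to L^2}\lesssim\|\nabla a\|_{L^\infty}$ from \cite{Cal} controls this term. The Moser product estimates control the terms in which a derivative falls on the first factor of $u\times|D|u$. Thus
\[
\Big|\frac d{dt}\|u-p\|_{H^m}^2\Big|\lesssim_m\big(\|\nabla u\|_{L^\infty}+\||D|u\|_{L^\infty}\big)\|u-p\|_{H^m}^2 .
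\]
The constraint $|u|=1$ was not used. The same computation applies, uniformly in $s$, to the regularized equation $\partial_tu=\chi(sD)\big(U(s)\times|D|U(s)\big)$, which is an ODE in $p+H^m$. Existence and the continuation criterion now follow as for symmetric hyperbolic systems \cite[Ch.~16, \S1]{Tay}. Finally, $u\cdot\partial_tu=0$ gives $|u|=1$.
\end{proof}

\section{Multilinear estimates}

Let $n\geq3$ and let $u$ be a smooth solution on $I=[0,T]$. With all norms taken over $I$, define
\begin{gather*}
b_k=\|P_ku\|_E+2^{-\frac{(n-1)k}2}\|P_ku\|_M,\qquad B_k=\sum_{j\geq k-3}2^{\frac{j-k}4}b_j,\qquad c_k=2^{\frac{kn}2}b_k,\\
\delta=\sup_kc_k,\qquad \beta_k=\sum_{j<k}c_j^2,\qquad \beta=\sum_{j\in\Z}c_j^2 .
\end{gather*}
A dyadic rescaling of $u$ shifts the sequence $(c_k)$. For $J=[a,b]\subset I$, Lemma~\ref{lem:V}, \eqref{eq:holder} and Bernstein's inequality give
\begin{equation}\label{eq:crude}
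\begin{gathered}
\|1_JP_ku\|_E\lesssim\|P_ku(a)\|_{L^2}+\|(\partial_t-i|D|)P_ku\|_{L^1(J;L^2)},\\
\|1_JP_ku\|_M\lesssim2^{\frac{kn}2}\|P_ku\|_{L^2(J;L^2)}.
\end{gathered}
\end{equation}
So $b_k$ is bounded and decays faster than any power of $2^{-k}$ as $k\to+\infty$. In particular the quantities above are finite. By \eqref{eq:holder}, the construction of Section~\ref{sec:passage} applies if $\delta$ is small.

\begin{prop}\label{prop:multi}
If $\delta$ is sufficiently small, depending only on $n$, then
\begin{align}
\|\eta\|_{L^2_{t,x}}+\|\eta\|_E+\|\eta\|_M&\lesssim\delta B_0,\label{eq:m1}\\
\|\cL f\|_N&\lesssim(1+\beta_0)\|f\|_E,\label{eq:m2}\\
\|\cT(w,w,w)+W\zeta\|_N&\lesssim\delta^2B_0,\label{eq:m3}\\
\|(\partial_t-i\Lambda-\cL)\zeta\|_N&\lesssim(1+\beta_0)\delta B_0.\label{eq:m4}
\end{align}
\end{prop}

\begin{proof}
We begin with bounds for the individual factors. For $r>0$ put
\[
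\gamma(r)=\sum_j\min\{2^jr,(2^jr)^{-1}\}^{\frac14}c_j ,
\]
a frequency envelope in the sense of \cite{T1}. It satisfies
\begin{equation}\label{eq:gamma}
\gamma(r)\lesssim\delta,\qquad \gamma(r')\leq\max\Big\{\frac r{r'},\frac{r'}r\Big\}^{\frac14}\gamma(r),\qquad \int_1^\infty\gamma(r)^2\frac{dr}r\lesssim\delta^2+\beta_0 .
\end{equation}
We have $\|P_ju\|_M\leq2^{-\frac j2}c_j$, and the kernel of $d_hQ_j$ has $L^1$ norm $\lesssim\min\{1,2^j|h|\}$. Therefore
\begin{equation}\label{eq:dh}
\sum_j\|d_hP_ju\|_M\lesssim|h|^{\frac12}\gamma(|h|).
\end{equation}
We claim that also
\begin{equation}\label{eq:dU}
\|\nabla_{s,t,x}U(s)\|_M+\|\nabla_{s,t,x}\nu(s)\|_M\lesssim s^{-\frac12}\gamma(s).
\end{equation}
The derivatives of $U$ in $s$ and $x$ are bounded by $C\sum_{2^js\leq8}2^{\frac j2}c_j$, which suffices. For the time derivative we use \eqref{eq:kernelform}, and then \eqref{eq:sym} with $f$ the kernel of $\chi(sD)$. As $|u(x)\times u(x+h)|\leq|d_hu(x)|$, we obtain from \eqref{eq:gamma} and \eqref{eq:dh}
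\[
\|\partial_tU(s)\|_M\lesssim\int\min\{1,|h|/s\}\,|h|^{\frac12}\gamma(|h|)K(h)\,dh\lesssim s^{-\frac12}\gamma(s).
\]

For fixed $y$ we regard $w_\lo(y)$ and $w_\hi(y)$ as functions of $(t,x)$. Since $\nu$ is the point of $S^2$ nearest to $U(1)$, we have $|u-\nu|\leq2|u-U(1)|$. So $w(0)$ and $w_\hi(0)$ have $M$ norm $\lesssim\gamma(1)$. Together with \eqref{eq:dh}, this gives for $a\in\{w_\lo,w_\hi\}$
\begin{equation}\label{eq:wM}
\|a(y)\|_M\lesssim\la y\ra^{\frac12}\gamma(\la y\ra)\lesssim\delta\la y\ra^{\frac12},\qquad \|a(y+h)-a(y)\|_M\lesssim\delta|h|^{\frac12}.
\end{equation}
The definition of $B_0$ gives
\begin{equation}\label{eq:wE}
\|w_\hi(y)\|_E\lesssim B_0,\qquad \|w_\hi(y+h)-w_\hi(y)\|_E\lesssim|h|^{\frac14}B_0 .
\end{equation}
Finally $w_\lo(y)=U(16)(x+y)-\nu(x)$, so $|w_\lo(y)|\lesssim\delta\la y\ra$ pointwise.

\medskip
{\it Proof of \eqref{eq:m1}.} The term $|w_\lo|^2$ does not contribute to \eqref{eq:eta}, because of its spectrum. With $u_\hi=\sum_{j\geq-3}P_ju$, we are left with
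\[
\eta=-\int\kappa(y)\,w_\lo(y)\cdot\sum_{|j|\leq3}P_ju(x+y)\,dy-\frac12P_0|u_\hi|^2 .
\]
Both terms, and also $|u_\hi|^2$ itself, have $L^2_{t,x}$ norm $\lesssim\delta B_0$ by \eqref{eq:holder}, \eqref{eq:wM} and \eqref{eq:wE}. The first term is bounded in $E$ and in $M$ by means of the pointwise bound on $w_\lo$. For the second term, Bernstein's inequality gives
\[
\big\|P_0|u_\hi|^2\big\|_M\leq\big\|P_0|u_\hi|^2\big\|_{L^2_tL^\infty_x}\lesssim\big\||u_\hi|^2\big\|_{L^2_{t,x}}\lesssim\delta B_0 .
\]
Only comparable frequencies contribute to it, so that
\[
\big\|P_0|u_\hi|^2\big\|_E\lesssim\sum_{j,j'\geq-3,\ |j-j'|\leq5}\|P_ju\|_{L^\infty_{t,x}}\|P_{j'}u\|_E\lesssim\delta B_0 .
\]

\medskip
{\it Proof of \eqref{eq:m2}.} By \eqref{eq:A}, \eqref{eq:dU} and the first bound in \eqref{eq:wM},
\begin{equation}\label{eq:pot}
\|A_\alpha f\|_N+\|Wf\|_N\lesssim\int_1^\infty\gamma(r)^2\frac{dr}r\,\|f\|_E\lesssim(1+\beta_0)\|f\|_E .
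\end{equation}
Translation invariance and Minkowski's inequality now give \eqref{eq:m2}.

\medskip
{\it Proof of \eqref{eq:m3}.} We have $\cT(w_\lo,w_\lo,w_\lo)=0$, since the expression integrated against $\kappa$ has spectrum in $\{|\xi|\leq\frac38\}$. There remain seven terms $\cT(a_1,a_2,a_3)$ with $a_i\in\{w_\lo,w_\hi\}$, each containing a factor $w_\hi$. We always place one such factor in $E$ and the other two factors in $M$. Write
\begin{gather*}
\cT(a_1,a_2,a_3)=\frac12\int\kappa(y)\,\pv\int H(y,y+h)K(h)\,dh\,dy,\\
H(y,y')=\big(e\cdot a_1(y')\big)(a_2\cdot a_3)(y)-\big(e\cdot a_1(y)\big)(a_2\cdot a_3)(y').
\end{gather*}

{\it (1): the region $|h|\leq1$.} By telescoping, $H(y,y+h)$ is a sum of three trilinear products, each containing one increment $a_i(y+h)-a_i(y)$. So \eqref{eq:wM} and \eqref{eq:wE} give
\[
\|H(y,y+h)\|_N\lesssim\delta^2B_0\la y\ra|h|^{\frac14}.
\]
Apply \eqref{eq:sym} and use $\int\la y\ra|d_h\kappa(y)|\,dy\lesssim|h|$. Since $|h|^{\frac54}K(h)$ is integrable near the origin, this region contributes $O(\delta^2B_0)$.

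{\it (2): the region $|h|>1$.} Here we treat the two products in $H$ separately. Suppose that at most one of the factors placed in $M$ is evaluated at $y+h$. Then the product has $N$ norm $\lesssim\delta^2B_0\la y\ra|h|^{\frac12}$, which is integrable against $|\kappa(y)|K(h)$. We can arrange this in all cases but one. The exception is the second product for $(a_1,a_2,a_3)=(w_\hi,w_\lo,w_\lo)$, namely
\[
-\big(e\cdot w_\hi(y)\big)|w_\lo(y+h)|^2 .
\]
In it we replace $|w_\lo(y+h)|^2$ by $|w_\lo(h)|^2$. The difference of these is
\[
\big(w_\lo(y+h)-w_\lo(h)\big)\cdot\big(w_\lo(y+h)+w_\lo(h)\big),
\]
so by \eqref{eq:wM} the error again has $N$ norm $\lesssim\delta^2B_0\la y\ra|h|^{\frac12}$. What remains contributes exactly $-W\zeta$, because $\int\kappa(y)\,e\cdot w_\hi(y)\,dy=\zeta$.

\medskip
{\it Proof of \eqref{eq:m4}.} Put $\mathcal R_\alpha^h(x)=\partial_\alpha e(x)\cdot z(x+h)+iA_\alpha(x)\zeta(x+h)$. By \eqref{eq:zeta},
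\begin{align*}
(\partial_t-i\Lambda-\cL)\zeta={}&\mathcal R_0^0+i\big(\cT(w,w,w)+W\zeta\big)\\
&-i\int\!\!\int_0^1\lambda(h)\sum_{j=1}^nh_j\mathcal R_j^{(1-\theta)h}(x+\theta h)\,d\theta\,dh .
\end{align*}
On the other hand, \eqref{eq:frame} yields
\[
\mathcal R_\alpha^h=iA_\alpha\,d_he\cdot z(\cdot+h)-(e\cdot\partial_\alpha\nu)\big[\eta(\cdot+h)-d_h\nu\cdot z(\cdot+h)\big].
\]
For the first term we use $|d_he|\lesssim\delta|h|$ and \eqref{eq:pot}. In the second, $\|\partial_\alpha\nu\|_M\lesssim\delta$, and the bracket has $L^2_{t,x}$ norm $\lesssim\delta\la h\ra B_0$ by \eqref{eq:m1} and \eqref{eq:dU}. Hence $\|\mathcal R_\alpha^h\|_N\lesssim(1+\beta_0)\delta\la h\ra B_0$. Together with \eqref{eq:m3}, this proves \eqref{eq:m4}.
\end{proof}

\section{The bootstrap argument}

Call a positive sequence $(m_k)_{k\in\Z}$ {\it admissible} if $2^{\frac12}\leq m_{k+1}/m_k\leq2^n$ for all $k$.

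\begin{thm}\label{thm:apriori}
Let $n\geq3$, and let $u$ be a smooth solution on $I=[0,T]$ whose data satisfy \eqref{eq:data} with $\epsilon=\epsilon(n,R)$ sufficiently small. Then $\delta\leq C_R\epsilon$, and for every admissible sequence
\begin{equation}\label{eq:weighted}
\sum_km_k^2\big(b_k+\|\phi_k\|_{V(I)}\big)^2\leq C_R\sum_km_k^2\|P_ku_0\|_{L^2}^2 .
\end{equation}
The constant $C_R$ depends only on $n$ and $R$.
\end{thm}

\begin{proof}
We first argue under the assumption
\begin{equation}\label{eq:boot}
(1+\beta)^4\delta\leq\delta_*,
\end{equation}
where $\delta_*=\delta_*(n)$ is small.

\medskip
{\it (1): a single frequency.} Since $Qz=z$, we have $\zeta-Q^a\zeta=e\cdot Q^az-Q^a(e\cdot z)$ for $a=1,2$. The bound $|\nabla_xe|\lesssim\delta$ then gives
\begin{equation}\label{eq:comm}
\|\zeta-Q^a\zeta\|_E+\|\zeta-Q^a\zeta\|_M\lesssim\delta b_0,\qquad a=1,2 .
\end{equation}
As $Q\Lambda=|D|Q$, the function $\phi_0=Q\zeta$ solves
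\[
(\partial_t-i|D|)\phi_0=Q\cL Q\phi_0+F,\qquad F=Q(\partial_t-i\Lambda-\cL)\zeta+Q\cL(\zeta-Q^2\zeta).
\]
By \eqref{eq:m2}, \eqref{eq:m4} and \eqref{eq:comm}, we have $\|F\|_N\lesssim(1+\beta_0)\delta B_0$. Apply Proposition~\ref{prop:linear} with $\mathcal A=Q\cL Q$ and $\Gamma\lesssim1+\beta_0$. This controls $\phi_0$ in $V(I)$ and $M$, and hence in $E$ by Lemma~\ref{lem:V}. We recover $z$ from
\[
|z|\leq|\phi_0|+|\zeta-Q\zeta|+|\eta|,
\]
using \eqref{eq:comm} and \eqref{eq:m1}. After rescaling, we have for every $k$
\begin{equation}\label{eq:main}
b_k+\|\phi_k\|_{V(I)}\lesssim\Theta(\beta_k)^{\frac12}\|P_ku_0\|_{L^2}+(1+\beta)^3\delta B_k .
\end{equation}

\medskip
{\it (2): summation.} Every admissible sequence satisfies
\begin{equation}\label{eq:schur}
m_kB_k\lesssim\sum_{j\geq k-3}2^{-\frac{j-k}4}m_jb_j .
\end{equation}
Put $a_k=2^{\frac{kn}2}\big(\|P_ku_0\|_{L^2}+(1+\beta)^3\delta B_k\big)$. By \eqref{eq:boot} and \eqref{eq:schur} with $m_k=2^{\frac{kn}2}$, we have $\sum a_k^2\lesssim R^2+1$. By \eqref{eq:main},
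\[
\beta_{k+1}-\beta_k=c_k^2\lesssim\Theta(\beta_k)a_k^2 .
\]
Since $\Theta$ is increasing,
\[
\int_0^\beta\frac{dr}{\Theta(r)}\leq\sum_k\frac{\beta_{k+1}-\beta_k}{\Theta(\beta_k)}\lesssim R^2+1 .
\]
The left side equals $\log\log(2+\beta)-\log\log2$, so $\beta$ is bounded in terms of $n$ and $R$. Now multiply \eqref{eq:main} by $m_k$ and take the $\ell^2$ or the $\ell^\infty$ norm. By \eqref{eq:boot} and \eqref{eq:schur}, the last term can be absorbed; it is finite by \eqref{eq:crude}. We obtain \eqref{eq:weighted}, as well as
\begin{equation}\label{eq:improved}
\beta\leq C_R,\qquad \delta\leq C_R\epsilon .
\end{equation}

\medskip
{\it (3): removal of \eqref{eq:boot}.} For $0<t\leq T$ let $c_k(t)$ be the quantity $c_k$ formed on $[0,t]$, and put $c_k(0)=2^{\frac{kn}2}\|P_ku_0\|_{L^2}$. Enlarging $C_R$, we may assume that \eqref{eq:improved} holds at $t=0$. By \eqref{eq:crude} and the smoothness of $u$,
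\[
c_k(t+\tau)\leq Cc_k(t)+C_{u,T}\,\tau^{\frac12}2^{-|k|},\qquad 0\leq t\leq t+\tau\leq T,
\]
with $C=C(n)$. Suppose that \eqref{eq:improved} holds at time $t$ and that $\tau\leq\tau_0(u,T,\epsilon)$. Then $(1+\beta)^4\delta\leq C_R'\epsilon$ at time $t+\tau$. If $\epsilon\leq\delta_*/C_R'$, we get \eqref{eq:boot}, and hence \eqref{eq:improved}, at time $t+\tau$. Finitely many such steps reach $T$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Main}}\label{sec:main}

The map $(u^1,-u^2,u^3)(-t)$ is again a solution, so we only consider $t\geq0$. Taking $m_k=2^{\sigma k}$ in \eqref{eq:weighted} gives
\begin{equation}\label{eq:dom}
\sum_k2^{2\sigma k}\sup_{0\leq t<T_+}\|P_ku(t)\|_{L^2}^2\lesssim_R\|u_0\|_{\dot H^\sigma}^2,\qquad \tfrac12\leq\sigma\leq n .
\end{equation}
Since $n>\frac n2+1$, this bounds $\nabla u$ and $|D|u$ in $L^\infty$. By Lemmas~\ref{lem:diff} and~\ref{lem:local} the solution is unique and global, and \eqref{eq:bounds} holds.

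Letting $T\to\infty$ in \eqref{eq:weighted}, we find on $[0,\infty)$
\begin{equation}\label{eq:L4}
\|P_ku\|_{L^4_{t,x}}^2\leq\|P_ku\|_M\|P_ku\|_E<\infty,\qquad \sup_T\|\phi_k\|_{V([0,T])}<\infty .
\end{equation}
The map $t\mapsto P_ku(t)$ is Lipschitz into $L^4$, because $\|\partial_tu\|_{L^2}\leq\|\nabla u\|_{L^2}$ is bounded. Hence $\|P_ku(t)\|_{L^4}\to0$ for each $k$. As $\|P_ku\|_{L^4}\lesssim2^{-\frac{|k|n}4}\|u-p\|_{H^{\frac n2}}$, it follows that $\|u(t)-p\|_{L^4}\to0$. Interpolation with the bound on $\|\nabla u\|_{L^\infty}$ gives $\|u(t)-p\|_{L^\infty}\to0$.

Next, $|\partial_se(s)|\lesssim s^{-1-\frac n4}\|u(t)-p\|_{L^4}$. So for fixed $k$ the frame $e(2^{-k})$ tends to $(1,i,0)$ uniformly in $x$ as $t\to\infty$, and
\[
\|\phi_k(t)-P_k(u^1+iu^2)(t)\|_{L^2}\to0 .
\]
By \eqref{eq:L4}, $S(-t)\phi_k(t)$ has finite quadratic variation on $[0,\infty)$, so it converges in $L^2$. The same is then true of $S(-t)P_k(u^1+iu^2)(t)$. Since $\|u-p\|_{L^2}$ is conserved, the limits have the form $P_kf_+$ with $f_+\in L^2$. Moreover $\|u^3-1\|_{L^2}=\frac12\|u-p\|_{L^4}^2\to0$. Dominated convergence in $k$, justified by \eqref{eq:dom}, yields \eqref{eq:scatter}. \qed

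\section{Proof of Theorem~\ref{thm:rough}}

As in Tataru's work on wave maps \cite{Tat}, we combine uniform control of high frequencies with stability in a weaker norm.

\medskip
{\it (1): density.} For $u_0\in\mathcal D$ form $U(s)$ and $\nu(s)$ as in Section~\ref{sec:passage}. As $s\to0$, we have $U(s)\to u_0$ in $p+H^{\frac n2}$ and
\[
\|\nu(s)-U(s)\|_{L^2}\leq\|u_0-U(s)\|_{L^2}=o(s^{\frac n2}).
\]
Moser's composition estimate gives $\|\nu(s)\|_{\dot H^n}\lesssim\|U(s)\|_{\dot H^n}=o(s^{-\frac n2})$. By interpolation, $\nu(s)-U(s)\to0$ in $H^{\frac n2}$. The maps $\nu(s)$ are smooth, and they satisfy the open condition \eqref{eq:data} for small $s$.

\medskip
{\it (2): convergence.} Consider a sequence of smooth data in $\mathcal D$ converging to $u_0$, and fix $T>0$. For each of the corresponding solutions, form $c_k$ and $\gamma$ on $[0,\infty)$. Apply \eqref{eq:weighted} with $m_k=2^{\frac{kn}2}\min\{1,2^{k-k_0}\}$. It follows that, uniformly along the sequence,
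\begin{equation}\label{eq:tails}
\lim_{k_0\to\infty}\sum_{k\geq k_0}c_k^2=0,\qquad \lim_{\rho\to0}\int_0^\rho\gamma(r)^2\frac{dr}r=0,\qquad \int_0^\infty\gamma(r)^2\frac{dr}r\lesssim_R1 .
\end{equation}
By the first of these, the solutions are Cauchy in $C([0,T];p+H^{\frac n2})$ as soon as they are Cauchy in $C([0,T];p+L^2)$.

To prove the latter, we show that each solution satisfies
\begin{equation}\label{eq:log}
\|P_ku\|_{L^2([0,T];L^\infty)}\lesssim2^{-\frac k2}\gamma(2^{-k})\sqrt{\log(2+2^kT)} .
\end{equation}
By scaling let $k=0$. Fix $0\neq g\in L^2$ with $\hat g\geq0$ supported in $\{|\xi|\leq\frac12\}$. Then $|S(t)g(x)|\gtrsim1$ for $|t|,|x|\leq1$. For each integer $0\leq j<T$, choose $x_j$ such that $\sup_{[j,j+1]}|P_0u(\cdot,x_j)|$ is at least half the supremum of $|P_0u|$ on $[j,j+1]\times\R^n$. Let $\psi=\sum_j1_{[j,j+1)}S(t-j)g(\cdot-x_j)$. Sobolev's inequality on the cylinders $[j,j+1]\times\{|x-x_j|\leq1\}$ gives
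\begin{align*}
\|P_0u\|_{L^2([0,T];L^\infty)}&\lesssim\sum_{a\leq1,\,|\alpha|\leq n}\|\psi\,\partial_t^a\partial_x^\alpha P_0u\|_{L^2_{t,x}}\\
&\lesssim\sqrt{\log(2+T)}\,\big(\|P_0u\|_M+\|\partial_tP_0u\|_M\big).
\end{align*}
Since $P_0u=U(1)-U(2)$, the bound \eqref{eq:log} follows from \eqref{eq:dU}.

Summing \eqref{eq:log} with the help of \eqref{eq:gamma}, we get
\[
\|d_hu\|_{L^2([0,T];L^\infty)}^2\lesssim|h|\,\gamma(|h|)^2\log(2+T/|h|).
\]
Let $u,\tilde u$ be two solutions of the sequence and $X=u-\tilde u$. In the rest of this step, $C$ may depend on $T$ and on the sequence, but not on the pair. By \eqref{eq:tails}, for $0<r<1$,
\[
\int_0^T\!\!\int_{|h|>r}\|d_hu\|_{L^\infty}\|d_h\tilde u\|_{L^\infty}K(h)\,dh\,dt\leq\frac12\log\frac1r+C .
\]
In Lemma~\ref{lem:diff} we use $|X|\leq2$ on the region $|h|\leq r$. This region then contributes $O(r\|\nabla u\|_{L^2}\|\nabla\tilde u\|_{L^2})$, which is at most $Cr$. By Gronwall's inequality,
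\[
\sup_{[0,T]}\|X(t)\|_{L^2}^2\leq Cr^{-\frac12}\big(\|X(0)\|_{L^2}^2+r\big).
\]
As $r$ is arbitrary, the sequence is Cauchy.

\medskip
{\it (3): the limit.} Interlacing two sequences shows that the limit $u$ depends only on $u_0$. A diagonal argument then shows that it depends continuously on $u_0$. Since $\frac n2\geq1$, we may pass to the limit in \eqref{eq:hwm}. The bound \eqref{eq:dom} for $\sigma\leq\frac n2$ and the bounds \eqref{eq:L4} are uniform along the sequence, and $u$ inherits them. For the second bound in \eqref{eq:L4}, note that $e(2^{-k})$ depends continuously, in the uniform norm, on $u(t)-p\in L^2$. The proof of \eqref{eq:scatter} in Section~\ref{sec:main} now applies to $u$ for $\sigma\leq\frac n2$. \qed

\section{Proof of Theorem~\ref{thm:2d}}

We find small data whose momentum exceeds their energy, which cannot happen for maps uniformly very close to $p$. For the focusing scalar half-wave equation, small data scattering is known to fail because of travelling waves with speed close to one \cite{BGLV}. The argument below uses only conservation laws.

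We work in the coordinates
\[
\Phi(v)=\Big(v\sqrt{1-\tfrac14|v|^2},\ 1-\tfrac12|v|^2\Big)\in\C\times\R,\qquad |v|<2 .
\]
The map $\Phi$ is a diffeomorphism onto $S^2\setminus\{-p\}$ which preserves the area form, and $|\Phi(v)-p|=|v|$. Define
\[
\mathcal P(v)=\operatorname{Im}\int_{\R^2}\bar v\,\partial_1v\,dx,\qquad\text{so that}\qquad |\mathcal P(v)|\leq\big\||D|^{\frac12}v\big\|_{L^2}^2 .
\]

\medskip
{\it (1): conservation of momentum.} Let $u$ be a smooth solution with $u(0)=\Phi(v_0)$ and $u(t_1)=\Phi(v_1)$, say with $t_1>0$. We claim that $\mathcal P(v_0)=\mathcal P(v_1)$, even if $u$ passes through $-p$ in between. Extend $u|_{[0,t_1]}$ by $\Phi((1+t)v_0)$ for $-1\leq t\leq0$, and by $\Phi((1+t_1-t)v_1)$ for $t_1\leq t\leq t_1+1$. For fixed $x_2$ the extended map equals $p$ at both ends of the time interval, and it tends to $p$ as $|x_1|\to\infty$. By the degree formula,
\[
\int_{-1}^{t_1+1}\!\!\int_\R u\cdot(\partial_tu\times\partial_1u)\,dx_1\,dt\in4\pi\Z .
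\]
This is a continuous and integrable function of $x_2$, so it vanishes. Now integrate it in $x_2$. The two added pieces contribute $\frac12\mathcal P(v_0)-\frac12\mathcal P(v_1)$. On $[0,t_1]$ the integrand equals $-\partial_1u\cdot|D|u$ by \eqref{eq:hwm}, and its integral over $\R^2$ is zero. This proves the claim.

\medskip
{\it (2): the obstruction.} Suppose $\|u(t)-p\|_{L^\infty}=\rho\ll1$, and write $u(t)=\Phi(v)$. Since $D\Phi(0)$ is an isometry, $|d_hv|\leq(1+C\rho)|d_hu|$. The formula $\||D|^{\frac12}f\|_{L^2}^2=\frac12\iint|d_hf|^2K(h)\,dh\,dx$ and the two conservation laws give
\[
\mathcal P(v_0)=\mathcal P(v)\leq(1+C\rho)^2\mathcal E(u_0).
\]
Hence $\inf_t\|u(t)-p\|_{L^\infty}>0$ whenever $\mathcal P(v_0)>\mathcal E(\Phi(v_0))$.

\medskip
{\it (3): the data.} Fix a real Schwartz function $G\neq0$ on $\R^2$ with spectrum in the unit disc. For small $a>0$ put
\[
\mu=a^{\frac32},\qquad g(x)=aG(x_1,\mu x_2),\qquad v=e^{3ix_1}g .
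\]
Constants may now depend on $G$ and $m$. We have $\|\Phi(v)-p\|_{H^m}\lesssim a\mu^{-\frac12}=a^{\frac14}$. The complex component of $\Phi(v)$ is $v-\frac18g^2v$, up to an error $O(a^5\mu^{-\frac12})$ in $H^1$. Therefore
\[
\mathcal E(\Phi(v))=\la|D|v,v\ra-\tfrac14\operatorname{Re}\la|D|v,g^2v\ra+\tfrac14\la|D|(g^2),g^2\ra+O(a^6\mu^{-1}).
\]
The spectrum of $v$ lies in $\{2\leq\xi_1\leq4,\ |\xi_2|\leq\mu\}$, so $\||D|v+i\partial_1v\|_{L^2}\leq\mu^2\|v\|_{L^2}$. Thus the first term is $\mathcal P(v)+O(a^2\mu)$, and the second is $-\frac34\|g\|_{L^4}^4+O(a^4\mu)$. The third is at most $\frac12\|g\|_{L^4}^4$, since $g^2$ has spectrum in $\{|\xi|\leq2\}$. Altogether,
\[
\mathcal E(\Phi(v))-\mathcal P(v)\leq-\tfrac14\|G\|_{L^4}^4\,a^{\frac52}+O(a^{\frac72}).
\]
Fix $a$ so small that this is negative and $\|\Phi(v)-p\|_{H^m}<\epsilon$. Both strict inequalities persist for $v_0(x)=\chi(x/r)v(x)$ with $r$ large. The map $u_0=\Phi(v_0)$ has the required properties. \qed

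\end{document}
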